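\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{claim}[lemma]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\mkk}{\textsc{Min $k$-Cut}}
\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\codim}{codim}

\title{A $5/4$ Inapproximability Bound for \mkk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\mkk{} has a polynomial time $2$-approximation, and Lokshtanov, Saurabh and Surianarayanan [FOCS 2020] gave a $(1+\epsilon)$-approximation in time $(k/\epsilon)^{O(k)}n^{O(1)}$. Much less is known about lower bounds for polynomial time. The factor $2$ is optimal under the Small Set Expansion Hypothesis, but standard assumptions have so far excluded only factors extremely close to $1$.

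We prove that \mkk{} has no polynomial time $(5/4-\epsilon)$-approximation unless SAT can be solved in time $2^{O(n^\delta)}$ for every $\delta>0$. In particular, the bound holds under the Exponential Time Hypothesis. Under a non-uniform, co-nondeterministic version of the assumption we also exclude $(5/4-\epsilon)$-approximate kernels of polynomial size, which answers a question of Lokshtanov et al.\ for these ratios. The main ingredients are a structure theorem for families that contain a majority of the hyperplanes of many subspaces, and a sparse version of the Grassmann graph whose only linear structure comes from satisfying assignments.
\end{abstract}

\section{Introduction}

A \emph{$k$-cut} of an edge weighted graph $G$ is a partition of its vertices into $k$ non-empty parts. Its weight is the total weight of the edges between different parts. The \mkk{} problem asks for a $k$-cut of the least weight, denoted $\opt(G,k)$. The problem is polynomial for each fixed $k$ and NP-hard in general~\cite{GH}.

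Saran and Vazirani~\cite{SV} gave a $(2-2/k)$-approximation, and no polynomial time algorithm with a constant ratio below $2$ is known. In time $f(k)n^{O(1)}$ one can do better. Gupta, Lee and Li~\cite{GLL} first broke the factor $2$, Kawarabayashi and Lin~\cite{KL} reached $5/3+\epsilon$, and Lokshtanov, Saurabh and Surianarayanan~\cite{LSS} obtained an approximation scheme. This leaves the question of how much of that progress can be carried over to polynomial time. In the same direction, Lokshtanov et al.\ asked whether there are lossy kernels of polynomial size with ratios between $1+\epsilon$ and $2-\epsilon$.

Lower bounds have been hard to come by. APX-hardness was claimed in~\cite{SV}, but no proof was published (see~\cite{Man}). Manurangsi~\cite{Man} proved that the factor $2$ is optimal under the Small Set Expansion Hypothesis, which is still open. The usual gadget reductions do not work here, because their locality creates small sets with few outgoing edges whether or not the source instance is satisfiable. Khot's quasi-random PCP~\cite{Khot} overcomes this for related problems, assuming that NP has no randomized subexponential algorithms, but for cut problems it only rules out a PTAS. Recently OpenAI~\cite{OAIsc} announced NP-hardness of approximating uniform sparsest cut. Conditionally on lemmas from that preprint, Rashkovits~\cite{Ras} derived a gap for \textsc{Densest $k$-Subgraph} on bounded degree graphs. Adding an apex vertex to his instances excludes a PTAS for \mkk{} if P${}\neq{}$NP, with a gap below $10^{-7}$.

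We prove a bound that is, to our knowledge, the first one substantially above $1$ under a standard worst-case assumption.

\begin{theorem}\label{thm:main}
For all $\epsilon,\delta>0$ there is a deterministic algorithm that, given a CNF formula of length $n$, runs in time $2^{O(n^\delta)}$ and outputs an unweighted multigraph $G$ and positive integers $k\geq 2$ and $b$, where $k$ and $b$ depend only on $n$, such that:
\begin{enumerate}
\item if the formula is satisfiable, then $\opt(G,k)\le(4/5+\epsilon)\,b\,(k-1)$;
\item otherwise, $\opt(G,k')\ge(1-\epsilon)\,b\,(k'-1)$ for every $k'\le k$.
\end{enumerate}
Hence \mkk{} has no polynomial, or even quasi-polynomial, time approximation with a constant ratio below $5/4$, unless $\mathrm{NP}\subseteq\bigcap_{\delta>0}\mathrm{DTIME}(2^{O(n^\delta)})$.
\end{theorem}

\begin{corollary}\label{cor:kernel}
Let $\alpha<5/4$. \mkk{} has no $\alpha$-approximate kernel~\cite{LPRS} of size polynomial in $k$, or in the number of cut edges, unless for every $\delta>0$ unsatisfiability has nondeterministic circuits of size $2^{O(n^\delta)}$.
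\end{corollary}

These results do not reach the factor $2$, and their assumptions are stronger than P${}\neq{}$NP. The only deep result used in the proof of Theorem~\ref{thm:main} is the Grassmann expansion theorem of Khot, Minzer and Safra~\cite{KMS}.

\paragraph{Overview of the Reduction.}
Splitting off $k-1$ single vertices costs the weight of the edges that touch them. Consider the inclusion graph between the $v$-dimensional (left) and $(v-1)$-dimensional (right) subspaces of a large space over $\F_2$. Duplicate vertices until the right side is twice as large as the left, and scale the weights so that right vertices have degree $1$. Scattered right vertices then cost $1$ each. The subspaces inside the kernel of a linear functional cost only $4/5$ each: they include one left vertex for every four right vertices, and the left ones bring no new edges.

To get below $1$, a set must contain more than half of the neighbors of many left vertices. So we want a version of this graph in which only satisfying assignments produce such sets. This is our main technical result. Write $x_+=\max(x,0)$.

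\begin{theorem}\label{thm:bip}
For every $\eta>0$ there is $\sigma=2^{1-v}$ with the following property. For every $\delta>0$, given a CNF formula of length $n$, one can compute in time $2^{O(n^\delta)}$ a distribution on pairs $(L,M)\in\mathcal L\times\mathcal M$ such that:
\begin{enumerate}
\item if the formula is satisfiable, there are sets $\mathcal L_0,\mathcal M_0$ with $\Pr[L\in\mathcal L_0]\ge\sigma/2$, $\Pr[M\in\mathcal M_0]\ge\sigma$ and $\Pr[L\in\mathcal L_0\text{ or }M\in\mathcal M_0]\le(1+2\eta)\sigma$;
\item otherwise, every $F_0:\mathcal M\to[0,1]$ with $\E F_0(M)\le2\sigma$ satisfies
\[\E_L\big(\E[F_0(M)\mid L]-\tfrac12\big)_+\le4\eta\,\E F_0(M).\]
\end{enumerate}
All marginal probabilities are multiples of $1/\Delta$, where $\Delta=2^{O(n^\delta)}$ depends only on $n$.
\end{theorem}

We encode an assignment as a multilinear form on $X^\ell$, where $\ell$ is constant and $\dim X=O(n^\delta)$. The space $X^{\otimes\ell}$ has far too many subspaces, so we keep only those given by a recursive low rank construction that we call a \emph{tower}. A low rank tensor has many decompositions. Because of this, two subspaces of a tower reveal almost nothing in common beyond their intersection, which removes the small sets caused by locality. The recursion is based on the Grassmannian expanders of Golowich~\cite{Gol} and of Dikstein, Liu and Wigderson~\cite{DLW}.

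The new feature of our towers is that they are built from \emph{correlated tuples} of vectors. As a result, a random check of the encoded assignment can be added to a tower without changing its distribution. This acts as noise that a correct encoding rarely notices. The hardest step is to show that any linear structure surviving the noise is a correct encoding. Sparse product noise is familiar from the short code~\cite{short}, and a recursive noise-tolerant gadget appears in the announced proof of the Unique Games Conjecture~\cite{OAIug}. We use no result from these works.

\paragraph{Guide to the paper.}
Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:checks} reduces SAT to checks on a multilinear form, and Section~\ref{sec:inner} proves the structure theorem. Section~\ref{sec:towers} constructs towers, and Section~\ref{sec:decode} contains the decoding argument. Section~\ref{sec:combine} proves the results stated above, and Section~\ref{sec:concl} lists open problems.

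\section{Notation and Preliminaries}\label{sec:prelim}

All vector spaces are finite and over $\F=\F_2$. The construction has a parameter $N$, which in the end is a large constant. It is chosen after all other constants, except for the tower sizes and the noise parameters, which are functions of $N$. In Sections~\ref{sec:prelim} and~\ref{sec:towers}--\ref{sec:combine}, ``bounded'', $O(1)$ and $o(1)$ refer to $N\to\infty$, uniformly in the formula and in the functions considered. \emph{Whp} means with probability $1-o(1)$. A random variable is $o(1)$ if it tends to $0$ in probability, and $f\approx g$ means $\|f-g\|_2=o(1)$.

\subsection{Arrays}

Let $K$ have bounded dimension. An \emph{array} on $V$ is a function $A:\Hom(K,V)\to[-1,1]$. Its Fourier coefficients $\hat A(Y)$ are indexed by $Y\in\Hom(V,K)$, with characters $\chi_Y(R)=(-1)^{\operatorname{tr}(YR)}$. Restricting $A$ to $V_0\le V$ means restricting it to $\Hom(K,V_0)$. The coefficient of the restriction at $Y_0$ is the sum of $\hat A(Y)$ over all extensions $Y$ of $Y_0$. A random array is \emph{invariant} if its distribution is $\GL(V)$-invariant.

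\begin{lemma}\label{lem:sep}
Let $\dim V\to\infty$, let $V_0\le V$ have bounded codimension, and let $A,A'$ be invariant arrays on $V$, jointly distributed in any way.
\begin{enumerate}
\item Whp, for every $Y_0$, all but at most one of the extensions $Y$ of $Y_0$ have $\hat A(Y)=o(1)$. Thus restriction to $V_0$ matches large coefficients one to one and changes their values by $o(1)$.
\item Let $V_1,\dots,V_p\ge V_0$ span $V$. If on each $V_i$ the Fourier coefficients of the restrictions of $A$ and $A'$ differ uniformly by $o(1)$, then $\|\hat A-\hat A'\|_\infty=o(1)$.
\end{enumerate}
\end{lemma}
\begin{proof}
By invariance and Parseval, the sum of $\hat A(Y)^2\hat A(Y')^2$ over distinct $Y,Y'$ that agree on $V_0$ has expectation at most $2^{-\dim V_0}$. Each $Y_0$ has boundedly many extensions, so (1) follows.

For (2), let $|\hat A(Y)|=\Omega(1)$. By (1), for each $i$ there is $Y_i$ agreeing with $Y$ on $V_i$ with $\hat A'(Y_i)=\hat A(Y)+o(1)$. The $Y_i$ agree on $V_0$, so they coincide by (1). Hence they equal $Y$. The same holds with $A$ and $A'$ exchanged.
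\end{proof}

\subsection{Grassmann Graphs and Linearity Testing}

Let $\Gr_t(V)$ be the set of $t$-dimensional subspaces of $V$, with the uniform measure. In the Grassmann graph, two of them are adjacent if they meet in dimension $t-1$. For $Q\le W\le V$, the \emph{zoom} $(Q,W)$ consists of the subspaces between $Q$ and $W$. Its \emph{rank} is $\dim Q+\codim W$. The \emph{density} of a set or function in a zoom is its average there.

\begin{theorem}[\cite{KMS}]\label{thm:kms}
For every $\gamma>0$ there are $\epsilon>0$ and $r$ such that the following holds for all large $v$ and all $V$ of large enough dimension. If a random step from a non-empty set $T\subseteq\Gr_v(V)$ stays in $T$ with probability at least $\gamma$, then $T$ has density at least $\epsilon$ in some zoom of rank at most $r$.
\end{theorem}

We also use the linearity test of~\cite{BLR}: a map between vector spaces with $\Pr[f(x)+f(y)\ne f(x+y)]\le\theta$ is $O(\theta)$-close to a linear map.

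\section{Reduction to Checks on a Multilinear Form}\label{sec:checks}

A \emph{frame} consists of spaces $U,X$ and surjective linear maps $P_{j,s}:U\to X$ for $j\in[\ell]$ and $s\in[S]$. For $u\in U^\ell$ put $P_su=(P_{1,s}u_1,\dots,P_{\ell,s}u_\ell)$. A \emph{check} is a map $c:U^\ell\to\F^S$. A function $f$ on $X^\ell$ \emph{fails} $c$ at $u$ if $\sum_sc_s(u)f(P_su)\ne0$. Failure probabilities refer to uniform $u$.

\begin{lemma}\label{lem:checks}
For all $C,\delta>0$ there are constants $\ell,S$ and $w>0$, and a polynomial time algorithm, with the following properties. Given a formula of length $n$, it outputs a frame whose dimensions are $O(n^\delta)$ and depend only on $n$, constantly many \emph{hard} checks, and one \emph{soft} check. The checks can be evaluated in polynomial time.
\begin{enumerate}
\item If the formula is satisfiable, some nonzero multilinear form $Z$ on $X^\ell$ never fails a hard check and fails the soft check with probability at most $w$.
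\item Otherwise, if $f:X^\ell\to\F$ fails each hard check with probability at most $\theta$ and the soft check with probability at most $Cw$, then $\Pr[f\ne0]=O(\theta)$.
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{A gap for tensors.} This step follows Austrin and Khot~\cite{AK}. Write the formula as quadratic equations over $\F$ in $y_1,\dots,y_{n'}$, where $n'=O(n)$ depends only on $n$. Consider the symmetric matrices $(M_{ij})_{0\le i,j\le n'}$ that satisfy $M_{ii}=M_{0i}$ and the linearized equations, with $M_{00}$ standing for $1$. A rank one matrix in this space has the form $yy^{\mathsf T}$, where $y_0=1$ and $y$ solves the equations. Conversely, each solution gives such a matrix.

The \emph{weight} of a multilinear form is the probability that it is nonzero on uniform arguments. A matrix has weight $1/4$ if its rank is one, and at least $3/8$ if its rank is larger. Let $\mathcal C$ be the $p$-th tensor power of our space of matrices. Minimum weight is multiplicative under tensor products of codes. So $\mathcal C$ has an element of weight $4^{-p}$ in the satisfiable case, and otherwise all its nonzero elements have weight at least $(3/8)^p$. Choose $p$ with $(3/2)^p\ge8C$.

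Let $d=\lceil3/\delta\rceil$ and $m=\lceil(n'+1)^{1/d}\rceil$. Padding with zeros, view each of the $2p$ arguments as an element of $(\F^m)^{\otimes d}$. Then $\mathcal C$ consists of tables $T:\mathbb Z_m^D\to\F$, where $D=2pd$. A sum of $h$ random rank one tensors has bias at most $(1-2^{1-d})^h$ against every nonzero functional. Using such sums in place of the $2p$ uniform arguments changes weights by at most $2p$ times this bias. For a large constant $h$, the two bounds on the weight become $2\cdot4^{-p}$ and $\frac12(3/8)^p$.

\emph{Encoding membership in $\mathcal C$.} Compute a nonzero matrix $H$, indexed by $\mathbb Z_m^D\times\mathbb Z_m^D$, whose kernel is $\mathcal C$. Fix $a_0,b_0$ with $H(a_0,b_0)=1$. Let $X=\F^{\mathbb Z_m^3}$ and $\ell=2D$. A multilinear form on $X^\ell$ is a table $Z(x,x')$ with $x,x'\in(\mathbb Z_m^3)^D=(\mathbb Z_m^D)^3$. Put $T(z)=Z((a_0,b_0,0),(0,0,z))$, and impose, for all values of the free indices,
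\begin{gather*}
Z(x+e,x')=Z(x,x'+e)\quad\text{for each of the $3D$ standard generators $e$},\\
Z((a,b,0),(0,0,z))=H(a,b)\,T(z),\qquad \textstyle\sum_bZ((a,b,b),0)=0.
\end{gather*}
The first two conditions say that $Z(x,x')=H(a,b)T(z)$ whenever $x+x'=(a,b,z)$. The third then says that $T\in\mathcal C$. So nonzero solutions $Z$ correspond to nonzero elements of $\mathcal C$.

\emph{The checks.} Turn each of these $3D+2$ conditions into a hard check by replacing the free index in each of the $\ell$ slots with a uniformly random vector and extending multilinearly. Here $H$ becomes a known coefficient. For each slot, add as a hard check the linearity test in that slot, with the other arguments uniform. The soft check evaluates $T$ on $2p$ sums of $h$ random rank one tensors, expanded into $h^{2p}$ terms.

Two adjustments give the required form. First, some checks have fixed vectors in $D$ of the slots. Multiply each such vector by a new random bit, and multiply the whole check by the product of these bits. This scales the failure probability by $2^{-D}$, and the argument in slot $j$ is now linear in the random choices for slot $j$. Second, to make these linear maps surjective, replace each term $Z(x_1,\dots,x_\ell)$ outside the linearity tests by
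\[\textstyle\sum_{\epsilon\in\F^\ell}Z(r_1+\epsilon_1x_1,\dots,r_\ell+\epsilon_\ell x_\ell)\]
with new uniform $r_j$. On multilinear forms this changes nothing. Let $u_j$ collect all random choices for slot $j$ in all checks, padded to a common space $U$, and let $[S]$ index all terms.

Item (1) holds with $w=2^{1-D}4^{-p}$. For (2), correct $f$ one slot at a time. Suppose it is already multilinear in the first $j-1$ slots. Fix the later arguments and view $f$ as a map from $X$ to $(j-1)$-linear forms. A nonzero such form has weight at least $2^{1-j}$, so on average this map fails the linearity test with probability $O(\theta)$. Replace it by the nearest linear map. In the end $f$ is $O(\theta)$-close to a multilinear $Z$.

The value of a hard check on $Z$ is a polynomial of constant degree in $u$. For small $\theta$ it therefore vanishes identically. If $Z\ne0$, then $Z$ fails the soft check with probability at least $2^{-D-1}(3/8)^p\ge2Cw$. This is impossible for small $\theta$, so $Z=0$.
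\end{proof}

\section{A Structure Theorem for Majorities of Hyperplanes}\label{sec:inner}

For $\phi:\Gr_{v-1}(V)\to[0,1]$ and $L\in\Gr_v(V)$, let $\bar\phi(L)$ be the average of $\phi$ over the hyperplanes of $L$. If $\phi$ indicates the subspaces through a fixed vector, then $\bar\phi$ is almost $1/2$ on every $L$ through that vector. We show that exceeding $1/2$ requires a zoom with $Q=0$.

\begin{proposition}\label{prop:inner}
For every $\eta>0$ there are $\alpha>0$ and $r\geq1$ such that the following holds for all large $v$ and all $V$ of large enough dimension. If $\phi:\Gr_{v-1}(V)\to[0,1]$ has density less than $\alpha$ in every zoom $(0,W)$ with $\codim W\le r$, then $\E(\bar\phi-\frac12)_+\le3\eta\,\E\phi$.
\end{proposition}

We first prove a covering lemma. Maximal dense zooms were studied for a related purpose by Minzer and Zheng~\cite{MZ}. Let $\vol(z)$ be the measure of a zoom $z$ in $\Gr_{v-1}(V)$. If $z=(Q,W)$ has rank at most $2r$, its measures in $\Gr_{v-1}(V)$ and in $\Gr_v(V)$ are both
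\begin{equation}\label{eq:vol}
\Theta_r\big(2^{-(\dim V-v)\dim Q-v\codim W}\big).
\end{equation}

\begin{lemma}\label{lem:cover}
For all $r$ and $\beta>0$, there is a family of zooms of rank at most $r$ and total volume $O_{r,\beta}(\E\phi)$ with the following property. Every zoom of rank at most $r$ in which $\phi$ has density at least $\beta$ lies in a member of the family.
\end{lemma}
\begin{proof}
Let $y$ be the smallest zoom containing two zooms $z,z'$ of rank at most $r$. By~\eqref{eq:vol} and modularity of dimension, $\vol(z\cap z')=O_r(\vol(z)\vol(z')/\vol(y))$. Also, only $O_r(1)$ zooms contain $z$.

Call a family $\mathcal Z$ of such zooms \emph{thin} if, for each zoom $y$, the members inside $y$ have total volume at most $2\vol(y)$. By the previous paragraph, a thin family of total volume $a$ satisfies $\|\sum_{z\in\mathcal Z}1_z\|_2^2\le C_ra$ for a constant $C_r\ge1$. Suppose that its members lie in $y$ and have $\phi$-density at least $\gamma$. Then $\gamma a\le\langle\phi1_y,\sum_z1_z\rangle$, and Cauchy--Schwarz gives
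\begin{equation}\label{eq:thin}
a\le C_r\gamma^{-2}\,\E[\phi1_y].
\end{equation}

Put $\beta_r=\beta$ and $\beta_{i-1}=\beta_i^2/C_r$. Call a zoom of rank $i\le r$ \emph{dense} if its $\phi$-density is at least $\beta_i$. Let $\mathcal Z$ consist of the inclusion-maximal dense zooms. We claim that the members inside any zoom $y$ have total volume at most $\vol(y)$.

Take a minimal counterexample $y$. It properly contains a member of $\mathcal Z$, so it is not dense. Select members inside $y$ of total volume between $\vol(y)$ and $2\vol(y)$. They form a thin family by minimality, and they have larger rank than $y$. So~\eqref{eq:thin} shows that $y$ is dense, a contradiction. Hence $\mathcal Z$ is thin, and~\eqref{eq:thin} with $y=(0,V)$ and $\gamma=\beta_0$ bounds its volume.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:inner}]
Suppose that the conclusion fails, and let $T=\{L:\bar\phi(L)\ge\frac12+\eta\}$. Since $\Pr[\bar\phi>\frac12]\le2\E\phi$, we have $\Pr[T]>\eta\E\phi$. We prove the following for $a=r,r-1,\dots,0$, with $r$ and $\epsilon_a>0$ depending only on $\eta$.
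\begin{quote}
$(*_a)$ The zooms $(Q,W)$ with rank at most $r$, $\dim Q\le a$ and $T$-density at least $\epsilon_a$ cover at least an $\epsilon_a$ fraction of $T$.
\end{quote}
Statement $(*_0)$ gives a zoom $(0,W)$ of $\phi$-density at least $\alpha:=\epsilon_0/2$, which proves the proposition.

Let $T'\subseteq T$ contain at least half of $T$. For $L'\in\Gr_{v-1}(V)$, let $t(L')$ be the fraction of the $L\supset L'$ that lie in $T'$. Then $\E[t\phi]\ge\Pr[T']/2$, so
\[\E t^2\ge\Pr[T']^2/(4\E\phi)\ge\eta\Pr[T']/8.\]
Thus a random step from $T'$ stays in $T'$ with probability at least $\eta/9$. Applying Theorem~\ref{thm:kms} repeatedly to the uncovered part of $T$ proves $(*_r)$.

Now assume $(*_a)$ with $a\ge1$, and take one of its zooms $(Q,W)$. If $Q=0$, its $\phi$-density is at least $\epsilon_a/2$. If $Q\ne0$, choose $L$ at random in the zoom, and a random hyperplane $L'$ of $L$. Fewer than half of the hyperplanes of $L$ contain $Q$, so
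\[\E[\phi(L')\,1_{Q\not\subseteq L'}]\ge\eta\epsilon_a.\]
Given that $L'\cap Q$ is a particular hyperplane $Q'$ of $Q$, the subspace $L'$ is uniform on at least half of the zoom $(Q',W)$. Hence $\phi$ has density at least $\eta\epsilon_a/2$ in some $(Q',W)$.

Apply Lemma~\ref{lem:cover} with $\beta=\eta\epsilon_a/2$. Its zooms with $\dim Q\le a-1$ cover an $\epsilon_a$ fraction of $T$, and their total measure is $O_\eta(\E\phi)=O_\eta(\Pr[T])$. For small enough $\epsilon_{a-1}$, those of $T$-density below $\epsilon_{a-1}$ cover at most an $\epsilon_a/2$ fraction of $T$. Discarding them proves $(*_{a-1})$.
\end{proof}

\section{Towers and Their Mixing}\label{sec:towers}

\subsection{Towers, Threads and Noise}

Fix a frame and powers of two $N\ll n_1\ll\dots\ll n_{\ell-1}$, to be specified in Lemma~\ref{lem:mix}. We consider $1$-towers on spaces of dimension at most $N$, and $(j+1)$-towers on spaces of dimension at most $n_jS$.

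\begin{definition}
We define the set $\Omega^j_V$ of \emph{$j$-towers} on $V$, and for each tower $\omega$ a linear map $\Pi_\omega:V\to X^{\otimes(\ell-j+1)}$. An $\ell$-tower is a linear map $\omega:V\to X$, and $\Pi_\omega=\omega$.

For $j<\ell$, let $I=(V^*)^S\times[n_j2^{-S\dim V}]$. Its $n_j$ elements are the \emph{pieces} of level $j$. The first component $(w_{i,1},\dots,w_{i,S})$ of a piece $i$ is its \emph{pattern}. Let $V'=\F^I\otimes\F^S$, with basis $e_{i,s}$. A $j$-tower is a pair $\omega=(u,\omega')\in U^I\times\Omega^{j+1}_{V'}$, and
\[\Pi_\omega(x)=\sum_{i,s}w_{i,s}(x)\;P_{j,s}u_i\otimes\Pi_{\omega'}(e_{i,s}).\]
\end{definition}

Random towers are uniform. The $\ell$-tower at the end of the recursion is the \emph{bottom map}.

Let $R:K\to V$ be injective. After composing all patterns with $R$, each pattern on $K$ occurs equally often. Numbering the pieces of each new pattern in a fixed way gives a tower $\omega R$ on $K$, with $\Pi_{\omega R}=\Pi_\omega R$. It is uniform if $\omega$ is. For invertible $R$ we keep the old numbers, so that $\GL(V)$ acts on $\Omega^j_V$.

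A \emph{thread} from $(\mu_1,\dots,\mu_S)\in(V^*)^S$ is a choice of one piece $i_h$ on each level $h=j,\dots,\ell-1$, such that $i_j$ has pattern $(\mu_1,\dots,\mu_S)$ and $i_{h+1}$ has pattern $(e^*_{i_h,1},\dots,e^*_{i_h,S})$. Let $\bar u_h=u_{i_h}$, and let $\bar u_\ell\in U$ be a new uniform vector. The thread has $S$ \emph{strands}. Strand $s$ has \emph{functional} $\mu_s$ and \emph{question} $x^s=(P_{h,s}\bar u_h)_{j\le h\le\ell}$.

To \emph{kick} strand $s$ is to add $x^s_\ell$ to the value of the bottom map at $e_{i_{\ell-1},s}$. (If $j=\ell$, add $\mu_s\otimes x^s_\ell$ to $\omega$.) By the definition of $\Pi_\omega$, a kick adds
\[\mu_s\otimes x^s_j\otimes\dots\otimes x^s_\ell\]
to $\Pi_\omega$. Kicking any set of strands, even a set that depends on $\bar u$, preserves the uniform distribution on towers.

A \emph{path} is a strand whose $S-1$ companions have functional $0$. For paths we allow the entries of each pattern to be listed in any order, so a path may use different maps $P_{h,s_h}$ on different levels.

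\begin{lemma}\label{lem:path}
Fix paths with distinct top pieces. The map $\Pi_\omega$ depends on the vectors of their pieces only through their questions. The joint distribution of $\Pi_\omega$ and the questions depends only on the functionals of the paths.
\end{lemma}
\begin{proof}
The companion strands contribute nothing to $\Pi_\omega$, which gives the first statement. For the second, suppose that at level $h$ a path continues through position $s$ of piece $i$, and could instead continue through position $s'$ of piece $i'$. Exchange the coordinates of $i$ and $i'$ in the next space, matching $e_{i,s}$ with $e_{i',s'}$. Redraw $u_i$ and $u_{i'}$ uniformly, subject to exchanging the values of $P_{h,s}u_i$ and $P_{h,s'}u_{i'}$. This preserves $\Pi_\omega$ and the questions. It also preserves the uniform distribution, because both maps are surjective. Repeat level by level.
\end{proof}

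\begin{definition}\label{def:noise}
Let $c$ be a check. Draw $\omega\in\Omega^1_K$ and $\mu\in K^*$ uniformly, and take a thread from $(\mu,\dots,\mu)$. Obtain $\tilde\omega$ by kicking the strands with $c_s(\bar u)=1$. The pair $(\Pi_\omega,\Pi_{\tilde\omega})$ is exchangeable, so it defines a reversible Markov operator $\mathcal N_c$ on the maps $\Pi_\omega$. The \emph{energy} of a function $F$ of these maps is $\mathcal E_c(F)=\E(F(\Pi_\omega)-F(\Pi_{\tilde\omega}))^2$.
\end{definition}

For a multilinear form $Z$, a step of $\mathcal N_c$ changes $Z\circ\Pi_\omega$ only if $Z$ fails $c$ at $\bar u$.

\subsection{The Mixing Lemma}

Fix at most $N$ threads, possibly none, and call their pieces \emph{marked}. For each $W\le V$ we define an operator $E_W$ on $L^2(\Omega^j_V)$. It forgets information that is invisible in $\Pi_\omega|_W$, but keeps the vectors of marked pieces. For $j=\ell$, let $E_W$ be the conditional expectation given $\omega|_W$.

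For $j<\ell$, group the pieces into \emph{$W$-classes} according to the restrictions of their patterns to $W$. The group $\GL(\F^I)$ acts on towers by
\[(u,\omega')g=(g^{-1}u,\ \omega'(g\otimes1)).\]
Let $\Gamma_W$ consist of the $g$ that preserve $\F^J$ for each $W$-class $J$ and satisfy $e_i^*g=e_i^*$ for each marked $i$. Such a $g$ changes neither $\Pi_\omega|_W$ nor any marked vector. Let $\mathsf G_W$ be the average over $\Gamma_W$.

For subspaces $A\le(\F^I)^*$ and $B\le V'$, let $\mathsf D_{A,B}$ be the tensor product of two operators: the conditional expectation over $u$ given $(\sum_ia_iu_i)_{a\in A}$, and the operator $E_B$ of the next level. Let $A_W$ be spanned by the $e_i^*$ for which $i$ is marked or has a pattern that does not vanish on $W$. Let $B_W$ be spanned by the $e_{i,s}$ with $w_{i,s}|_W\ne0$. Define
\[\mathsf D_W=\mathsf D_{A_W,B_W},\qquad E_W=\mathsf G_W\mathsf D_W.\]
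The two factors commute, because $\Gamma_W$ preserves $A_W$ and $B_W$. Induction on the levels gives the following facts.
\begin{itemize}
\item $E_W$ is a conditional expectation, and its range grows with $W$.
\item The definition is equivariant under automorphisms of $V$ that fix the marked patterns.
\item $E_W$ fixes every function of $\Pi_\omega|_W$ and the marked vectors.
\item $E_0$ is the conditional expectation given the marked vectors.
\end{itemize}

\begin{lemma}\label{lem:mix}
For all $N,\ell,S$ and $\lambda>0$, one can choose $n_1,\dots,n_{\ell-1}$, independently of the frame, so that on every level $\|E_WE_{\tilde W}-E_{W\cap\tilde W}\|\le\lambda$ for all $W,\tilde W\le V$.
\end{lemma}
\begin{proof}
On level $\ell$ the identity is exact. On level $j<\ell$, let every pattern occur on at least $\rho$ unmarked pieces. We first take $\rho$ large. By induction on $\ell-j$, we then choose the lower levels to have an error $\lambda'$ that is as small as we like. Put $Q=W\cap\tilde W$.

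\emph{Step 1: $\|\mathsf G_W\mathsf G_{\tilde W}-\mathsf G_Q\|\to0$ as $\rho\to\infty$.}
Let $J\ne J'$ be $W$-classes in the same $Q$-class, and let $J^\circ$ be the unmarked part of $J$. The abelian group
\[H=H_{J,J'}=\{1+a:a\in\Hom(\F^{J'},\F^{J^\circ})\}\]
is normalized by $\Gamma_W$. Functionals on $W$ and $\tilde W$ that agree on $Q$ have a common extension. So some $\tilde W$-class meets each of $J$ and $J'$ in at least $\rho$ unmarked pieces. Hence $\Gamma_{\tilde W}$ contains the subgroup $H_0\le H$ given by some $\rho\times\rho$ block. Let $\mathsf H$ and $\mathsf H_0$ be the averages over $H$ and $H_0$.

A nontrivial character of $H$ is a nonzero matrix, on which $\Gamma_W$ acts independently from both sides. On each side, a nonzero vector is sent to a vector whose unmarked part is uniform, or uniform among nonzero vectors. So a random conjugate of the character is trivial on $H_0$ with probability at most $2^{1-\rho}$. The components of a $\Gamma_W$-invariant function at conjugate characters have equal norms. Therefore $\|(\mathsf H_0-\mathsf H)\mathsf G_W\|^2\le2^{1-\rho}$.

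It follows that $\mathsf G_W\mathsf G_{\tilde W}=\mathsf G_W\mathsf H_0\mathsf G_{\tilde W}$ is close to $\mathsf G_W\mathsf H\mathsf G_{\tilde W}=\mathsf H\mathsf G_W\mathsf G_{\tilde W}$. So for a unit vector $f$, the vector $\mathsf G_W\mathsf G_{\tilde W}f$ is almost fixed by every $H_{J,J'}$. By block Gaussian elimination, each element of $\Gamma_Q$ is a product of elements of these groups and of $\Gamma_W$, and the number of factors depends only on the number of classes. Thus $\mathsf G_W\mathsf G_{\tilde W}f$ is close to its $\Gamma_Q$-average, which is $\mathsf G_Qf$.

\emph{Step 2: $\|(\mathsf D_W-\mathsf D_Q)\mathsf G_Q\|^2\le2^{2-\rho}$ if $\lambda'$ is small enough.}
Let $\bar{\mathsf D}$ be the average of the $\Gamma_Q$-conjugates of $\mathsf D_W$. For $\Gamma_Q$-invariant $f$ we have $\|(\mathsf D_W-\mathsf D_Q)f\|^2=\langle f,(\bar{\mathsf D}-\mathsf D_Q)f\rangle$. The operator $\bar{\mathsf D}-\mathsf D_Q$ is positive semidefinite, and its $t$-th power is $\bar{\mathsf D}^t-\mathsf D_Q$. A product of $t$ random conjugates of $\mathsf D_W$ is within $t\lambda'$ of $\mathsf D_{A,B}$, where $A$ and $B$ are the intersections of $t$ random images of $A_W$ and of $B_W$.

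A vector outside $B_Q$ has a nonzero component in some $\F^J\otimes e_s$, where $J$ is a $Q$-class whose $s$-th functional vanishes on $Q$. At least $\rho$ unmarked $i\in J$ have $w_{i,s}|_W=0$. So the vector lies in a random image of $B_W$ with probability at most $2^{-\rho}$. The same bound holds for a functional outside $A_Q$, using the $Q$-class of the zero pattern. By a union bound, $(A,B)=(A_Q,B_Q)$ except with probability $2^{n_jS+1-\rho t}$. Hence
\[\|\bar{\mathsf D}-\mathsf D_Q\|^t\le2^{n_jS+1-\rho t}+t\lambda'.\]
Take $t=n_jS+1$ and $\lambda'$ small.

Finally, $E_WE_{\tilde W}=\mathsf D_W\mathsf G_W\mathsf G_{\tilde W}\mathsf D_{\tilde W}$. By the two steps, this is close to $\mathsf D_Q\mathsf G_Q\mathsf D_{\tilde W}=E_Q$.
\end{proof}

From now on we take $\lambda=1/N$, and we ensure that each pattern occurs at least $N$ times.

\begin{remark}\label{rem:pin}
We need one variant, with no marks. Let $j<\ell$, and fix a top level piece $i$ whose pattern is nonzero only in position $s$. Leave $i$ out of all classes, so that the groups $\Gamma_W$ do not touch it. Add $e_i^*$ to every $A_W$ and $e_{i,s}$ to every $B_W$. The same proof applies. Now $E_0$ is the conditional expectation given $u_i$, tensored with $E_{\langle e_{i,s}\rangle}$.
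\end{remark}

\subsection{The Array of a Function}

Call $F:\Omega^j_K\to[-1,1]$ \emph{admissible} if $E_KF=F$ in the absence of marks. Every function of $\Pi_\omega$ with values in $[-1,1]$ is admissible, and admissible functions do not depend on how the pieces of one pattern are numbered. For injective $R$ with image $W$, the $[-1,1]$-valued functions fixed by $E_W$ are exactly the functions $F(\omega R)$ with $F$ admissible.

For $\omega\in\Omega^j_V$ put $F_\omega(R)=F(\omega R)$, and $F_\omega(R)=0$ if $R$ is not injective. This is an invariant array. Unless it is called $K$, the space carrying a tower has dimension tending to infinity with $N$.

\begin{lemma}\label{lem:local}
Let $F$ be admissible, and let $\psi(t)=t^2q(t)$, where $q$ is a fixed polynomial with $|q|\le1$ on $[-1,1]$. There is an admissible $G$ with $G_\omega\approx\sum_Y\psi(\hat F_\omega(Y))\chi_Y$.
\end{lemma}
\begin{proof}
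Fix an injective $R$ with image $Q$. For $a\ge2$,
\[\textstyle\sum_Y\hat F_\omega(Y)^a\chi_Y(R)=\E_{R_1+\dots+R_a=R}\prod_iF_\omega(R_i).\]
Each product is fixed by $E_W$, where $W$ is the sum of the images of the $R_i$. Two independent choices of $W$ whp intersect in $Q$. By Lemma~\ref{lem:mix}, the squared norm of the left side is within $o(1)$ of the squared norm of its image under $E_Q$. So $E_Q$ changes it by $o(1)$. Define $G(\omega R)$ by applying $E_Q$ to $\sum_Y\psi(\hat F_\omega(Y))\chi_Y(R)$. By equivariance, $G$ does not depend on $R$.
\end{proof}

\section{Decoding Large Fourier Coefficients}\label{sec:decode}

The goal of this section is the following statement.

\begin{proposition}\label{prop:decode}
Apply Lemma~\ref{lem:checks} to an unsatisfiable formula, and fix $K$ and $\tau_0>0$. Let $F$ be a $[0,1]$-valued function of $\Pi_\omega$, $\omega\in\Omega^1_K$. Suppose that its energy is $o(1)$ for each hard check and at most $C\tau_0^2w/20$ for the soft check. If $\dim V=N/2$, then whp $|\hat F_\omega(Y)|\le\tau_0$ for all $Y\ne0$.
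\end{proposition}

We first show that kicks do not move large coefficients, because their movements would define a form passing the checks. We then show that every large coefficient other than $Y=0$ must move.

Call an admissible $F$ on $\Omega^j_K$ \emph{inert} if, for every path, kicking the path changes $F$ by $o(1)$ in $L^2$.

\begin{lemma}\label{lem:inert}
Let $j\in[\ell]$, and let $F$ on $\Omega^j_K$ be inert. If $\dim V\le N$ and $\dim V\to\infty$, then $\max_{Y\ne0}|\hat F_\omega(Y)|=o(1)$.
\end{lemma}

\subsection{Reading a Form from the Kicks}

\begin{proof}[Proof of Proposition~\ref{prop:decode} assuming Lemma~\ref{lem:inert}]
Suppose that the conclusion fails with probability bounded away from $0$ along a sequence $N\to\infty$. We may pass to subsequences. At most $4/\tau_0^2$ coefficients exceed $\tau_0/2$ in absolute value. So we may assume that the expected counting measure of these absolute values converges weakly. Pick $\tau\in(\tau_0/2,\tau_0)$ that is not an atom of the limit, and put
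\[\Spec(\omega)=\{Y:|\hat F_\omega(Y)|>\tau\}.\]
Whp no coefficient has absolute value $\tau+o(1)$. This has two consequences.

First, by Lemma~\ref{lem:sep}, restriction between spaces of dimension $N/2+O(1)$ is whp a bijection between the spectra.

Second, the sequence $\tau^21_{\Spec(\omega)}(Y)$ can be approximated in $\ell_1$ by $\psi(\hat F_\omega(Y))$ with $\psi$ as in Lemma~\ref{lem:local}. Both the error and the exceptional probability can be made arbitrarily small by the choice of $\psi$. Hence there is an admissible $G$ with
\begin{equation}\label{eq:G}
G_\omega\approx\tau^2\sum_{Y\in\Spec(\omega)}\chi_Y.
\end{equation}
It suffices to show that kicking a path whp leaves $\Spec(\omega)$ unchanged. Indeed, composing with a random $R$ then shows that $G$ is inert. Lemma~\ref{lem:inert} and~\eqref{eq:G} give $\Spec(\omega)\subseteq\{0\}$ whp, a contradiction.

\emph{Answers.} Take boundedly many paths, and possibly all $S$ strands of one further thread. Suppose there are $a$ strands in total, with linearly independent functionals $\mu_1,\dots,\mu_a$ on a space of dimension $N/2+a$. Let $V_0$ be the common kernel of these functionals, and let $V_p$ be the common kernel of all but $\mu_p$.

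No kick affects the array on $V_0$, and only the kick of strand $p$ affects it on $V_p$. Match spectra through their restrictions to $V_0$. Then whp each $Y\in\Spec(\omega)$ has \emph{answers} $d_Y(1),\dots,d_Y(a)\in K$ such that kicking any set $D$ of strands moves $Y$ to
\begin{equation}\label{eq:move}
Y+\sum_{p\in D}\mu_p\otimes d_Y(p).
\end{equation}
Call $\{d_Y:Y\in\Spec(\omega)\}\subseteq K^a$ the \emph{answer set}.

\begin{claim}\label{cl:context}
Whp the answer set equals a fixed function of the vectors $\bar u$ of the threads involved.
\end{claim}
\begin{proof}
Mark these threads, and fix their new vectors $\bar u_\ell$. Let $\tilde\omega$ be the result of kicking all $a$ strands. The number of $Y$ with $d_Y=d$ is approximated by
\[\textstyle\tau^{-4}\sum_Y\psi(\hat F_\omega(Y))\;\psi\big(\hat F_{\tilde\omega}(Y+\sum_p\mu_p\otimes d_p)\big).\]
Expand this as in Lemma~\ref{lem:local}. It becomes a fixed linear combination of averages of signed products of boundedly many values $F_\omega(R_i)$ and $F_{\tilde\omega}(R_i)$.

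Each product is a function of the marked vectors and of $\Pi_\omega|_W$, where $W$ is the sum of the images of the $R_i$. Two independent choices of $W$ whp intersect trivially. By Lemma~\ref{lem:mix}, the expected conditional variance given the marked vectors is $o(1)$. We are approximating integers, so the claim follows.
\end{proof}

For $T$ paths with questions $\mathbf x\in(X^\ell)^T$, Lemma~\ref{lem:path} shows that the function in Claim~\ref{cl:context} can be taken to depend on $\mathbf x$ alone, and to be the same for all kinds of path. Call it $\mathcal A(\mathbf x)$.

Restricting to the kernel of $\mu_p$ removes strand $p$ from the experiment. So whp, deleting a question deletes the corresponding coordinate of the answer set. Restricting to the kernels of $S-1$ functionals of a thread turns its remaining strand into a path.

\emph{A list of functions.} We pin down the answers by conditioning on a few of them, as in direct product testing~\cite{IKW}. Along a subsequence, $\E|\mathcal A(\mathbf x)|$ converges for each $T$. The limits are non-decreasing in $T$ and at most $\tau^{-2}$. Given a small $\theta>0$, choose $T$ so that the limits for $T$ and $T+1$ differ by less than $\theta$.

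Except with probability $O(\theta)$ over $\mathbf x$ and one further question $x$, each $d\in\mathcal A(\mathbf x)$ has a unique extension in $\mathcal A(\mathbf x,x)$. Let $f_{\mathbf x,d}(x)\in K$ be the last coordinate of this extension, and let it be $0$ if there is no unique extension.

Now take $T$ paths and a full thread with vectors $\bar u$. Apply the previous paragraph to each strand of the thread. Except with probability $O(\theta)$, the answer set is
\[\big\{\big(d,\,f_{\mathbf x,d}(P_1\bar u),\dots,f_{\mathbf x,d}(P_S\bar u)\big):d\in\mathcal A(\mathbf x)\big\}.\]
Let $V_*$ be the subspace on which the functionals of the paths vanish and those of the thread coincide. Kick the strands with $c_s(\bar u)=1$. After composing with a random map $K\to V_*$, this is the experiment of Definition~\ref{def:noise}. So the expected squared distance between the old and new arrays on $V_*$ is $\mathcal E_c(F)+o(1)$.

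Suppose that some $f_{\mathbf x,d}$ fails $c$ at $\bar u$. By~\eqref{eq:move}, an element of the spectrum on $V_*$ moves to a different extension of its restriction to $V_0$. By Lemma~\ref{lem:sep}, the squared distance is then at least $\tau^2-o(1)$. Therefore
\[\Pr_{\mathbf x,\bar u}\big[\text{some $f_{\mathbf x,d}$ fails $c$ at $\bar u$}\big]\le\mathcal E_c(F)/\tau^2+O(\theta).\]
The right side is $O(\theta)$ for hard checks. For the soft check it is at most $Cw/4$ if $\theta$ is small.

By Markov's inequality, for at least half of the choices of $\mathbf x$, every $f_{\mathbf x,d}$ fails each hard check with probability $O(\theta)$ and the soft check with probability at most $Cw$. Apply Lemma~\ref{lem:checks} to each coordinate of $K$. It shows that these functions are nonzero with probability $O(\theta)$.

Except with probability $O(\theta)$, we have $\mathcal A(x)=\{f_{\mathbf x,d}(x):d\in\mathcal A(\mathbf x)\}$. The left side does not depend on $\mathbf x$. Hence $\mathcal A(x)\subseteq\{0\}$ except with probability $O(\theta)$. The hidden constants do not depend on $T$, and $\theta$ was arbitrary. So kicking a path whp leaves the spectrum unchanged.
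\end{proof}

\subsection{Inert Functions Have No Large Coefficients}

\begin{proof}[Proof of Lemma~\ref{lem:inert}]
We use downward induction on $j$, for all $K$. We also use the fact that a nontrivial character of a matrix space equals $-1$ on a random $a\otimes b$ with probability at least $1/4$. So a function that is almost invariant under random rank one translations is almost invariant under all translations. For $j=\ell$, this shows that an inert function has variance $o(1)$, which proves the base case.

Let $j<\ell$. Fix $s\in[S]$ and $0\ne\mu\in V^*$. Let $b=\dim V$, and take pieces $1,\dots,b$ whose pattern has $\mu$ in position $s$ and $0$ elsewhere. Let $z\in U$ be uniform. For $y\in\F^b$, obtain $\omega_y$ from $\omega$ by adding $y_iz$ to $u_i$ for each $i\le b$.

\begin{claim}\label{cl:top}
$\|\hat F_\omega-\hat F_{\omega_{e_1}}\|_\infty=o(1)$.
\end{claim}
\begin{proof}
Let $\Phi(y,y')=\E_R[F_{\omega_y}(R)F_{\omega_{y'}}(R)]$. We first express $\Phi$ through a function on the next level.

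Use Remark~\ref{rem:pin} with piece $1$. For fixed $z$, the term of $\Phi(0,e_1)$ indexed by $R$ is fixed by $E_{\operatorname{im}R}$. Two random images whp intersect trivially, so $\Phi(0,e_1)\approx E_0\Phi(0,e_1)$. The right side is a function of $z$, $u_1$ and $\omega'e_{1,s}$, and it is admissible in the last argument. Here we regard a vector as a map from $\F$, so that $\omega'e_{1,s}\in\Omega^{j+1}_\F$.

The elementary matrix with $e_2\mapsto e_1+e_2$ lies in $\Gamma_V$ and commutes with $\omega\mapsto\omega_{e_1}$, so it preserves $\Phi(0,e_1)$. It also fixes $e_{1,s}$, and it replaces $u_1$ by $u_1+u_2$. Hence we may average over $u_1$. This gives an admissible $F'_z$ with $\Phi(0,e_1)\approx F'_z(\omega'e_{1,s})$.

For $y\ne y'$, replace $\omega$ by $\omega_yg$, where $g\in\GL(\F^b)\le\Gamma_V$ sends $e_1$ to $y+y'$. We obtain, with the same error,
\begin{equation}\label{eq:gram}
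\Phi(y,y')\approx F'_z\big(\omega'((y+y')\otimes e_s)\big).
\end{equation}

Every path of $\omega'e_{1,s}$ extends, through piece $1$, to a path of $\omega$ and of $\omega_{e_1}$. Since $F$ is inert, kicking it changes $\Phi(0,e_1)$ by $o(1)$. So $F'_z$ is inert, whp over $z$. By induction, its array on $\F^b\otimes e_s$ has all nontrivial coefficients $o(1)$. By~\eqref{eq:gram}, the operator with kernel $\Phi$ has norm $o(1)$ on the mean zero functions in $L^2(\F^b)$. But $\Phi$ is the Gram matrix of the arrays $F_{\omega_y}$. Therefore
\[\max_Y\operatorname{Var}_y\hat F_{\omega_y}(Y)=o(1).\]

All arrays $F_{\omega_y}$ agree on $\ker\mu$. By Lemma~\ref{lem:sep}, for almost all $y$ their coefficients above any fixed threshold lie in a bounded set that does not depend on $y$. Hence $\|\hat F_{\omega_y}-\hat F_{\omega_{y'}}\|_\infty=o(1)$ for random $y,y'$. All pairs $y\ne y'$ give the same joint distribution of arrays, which proves the claim.
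\end{proof}

Now take two pieces $i,i'$ whose patterns together consist of $2S$ independent functionals. Let $g$ be the elementary matrix with $e_{i'}\mapsto e_i+e_{i'}$. We compare $F_\omega$ with $F_{\omega g}$ on $S+1$ subspaces.
\begin{itemize}
\item On the subspace $W$ where the two patterns coincide, the arrays are equal, since $g\in\Gamma_W$.
\item For each $s$, consider the subspace on which all $2S$ functionals except $w_{i,s}$ vanish. There, piece $i'$ is invisible, and $g$ only adds the independent vector $u_{i'}$ to $u_i$. By Claim~\ref{cl:top} for this subspace, the coefficients change by $o(1)$.
\end{itemize}
These subspaces span $V$ and contain the common kernel of the $2S$ functionals. By Lemma~\ref{lem:sep}(2), $\|\hat F_\omega-\hat F_{\omega g}\|_\infty=o(1)$.

Let $G$ be given by Lemma~\ref{lem:local} with $\psi(t)=t^2$. Then $G_\omega\approx G_{\omega g}$. For random $R$, the patterns of $i$ and $i'$ restrict to any prescribed pair of patterns on $K$ with probability $\Omega(1)$. So for all distinct $K$-classes $J,J'$, the function $G$ on $\Omega^j_K$ is almost fixed by an elementary matrix in $H_{J,J'}$.

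Since $G$ is $\Gamma_K$-invariant, it is almost fixed by every $1+a\in H_{J,J'}$ with $a$ of rank one, and hence by all of $H_{J,J'}$. There are boundedly many $K$-classes. So block Gaussian elimination shows that $G$ is almost fixed by all of $\GL(\F^I)$.

For injective $R$ and $R'$, the towers $\omega R$ and $\omega R'$ differ by a permutation matrix. Thus $G(\omega R)\approx G(\omega R')$, and the array $G_\omega$ is almost constant. Its coefficients are $\hat F_\omega(Y)^2+o(1)$, which proves the lemma.
\end{proof}

\section{Combining the Pieces: Proof of Theorem~\ref{thm:main}}\label{sec:combine}

\begin{proof}[Proof of Theorem~\ref{thm:bip}]
We may assume that $\eta$ is small and rational. Take $\alpha$ and $r$ from Proposition~\ref{prop:inner}. Choose $v$ large enough for that proposition, and so that $\sigma=2^{1-v}<\alpha/8$. Put
\[K=\F^{v-1},\qquad\tau_0=\alpha2^{-rv}/4,\qquad C=40/(\eta\sigma\tau_0^2).\]
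Apply Lemma~\ref{lem:checks}, and then take $N$ large and even. Let $\mathcal N_{\rm hard}$ be the average of $\mathcal N_c$ over the hard checks, and define
\[\beta=\frac{\eta\sigma}{wN},\qquad\mathcal N=\tfrac12\mathrm{Id}+\tfrac12\big((1-\beta)\mathcal N_{\rm hard}+\beta\mathcal N_{\rm soft}\big).\]
Let $L=\Pi_\omega$ for a uniform $\omega\in\Omega^1_{\F^v}$. Choose a uniform injection $R:K\to\F^v$, and obtain $M$ from $LR$ by $N$ steps of $\mathcal N$. This walk is stationary. A tower consists of constantly many vectors in $U$ and $X$. So the distribution can be computed in time $2^{O(n^\delta)}$, and we can take $\Delta$ to be the number of towers.

\emph{Completeness.} Let $Z$ be given by Lemma~\ref{lem:checks}, and let $\mathcal L_0$ and $\mathcal M_0$ consist of the maps annihilated by $Z$. When everything else is fixed, $Z\circ\Pi_\omega$ is linear in the bottom map. So these sets have probabilities at least $\sigma/2$ and $\sigma$.

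For an upper bound, take a tower on $V=\F^N$. The fraction of $R:K\to V$ with $Z\Pi_\omega R=0$ is $1$ if $Z\Pi_\omega=0$, and $\sigma$ otherwise. By Lemma~\ref{lem:mix}, it has variance $o(1)$. Kicking a path with a nonzero functional changes $Z\Pi_\omega$ with probability at least $2^{-\ell}$, so $\Pr[Z\Pi_\omega\ne0]\ge2^{-\ell-1}$. Hence $Z\Pi_\omega\ne0$ whp, and $\Pr[M\in\mathcal M_0]=\sigma+o(1)$.

If $L\in\mathcal L_0$ but $M\notin\mathcal M_0$, then some step of the walk changed the composition with $Z$. This has probability at most $\beta Nw=\eta\sigma$, which proves (1).

\emph{Soundness.} Let $F=\mathcal N^NF_0$ and $\nu=\E F_0\le2\sigma$. The spectrum of $\mathcal N$ lies in $[0,1]$, so
\[\langle F,(\mathrm{Id}-\mathcal N)F\rangle\le\max_{x\in[0,1]}x^{2N}(1-x)\le1/(2N).\]
Thus the hard energies of $F$ are $o(1)$, and its soft energy is at most $2/(\beta N)=C\tau_0^2w/20$. So Proposition~\ref{prop:decode} applies.

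Let $\dim V=N/2$. For $\omega\in\Omega^1_V$ and $L'\in\Gr_{v-1}(V)$, let $\phi_\omega(L')$ be the average of $F_\omega(R)$ over the $R$ with image $L'$. The quantity we must bound is $\E_\omega\E(\bar\phi_\omega-\frac12)_+$. Put $m_\omega=\E\phi_\omega$, so that $\E m_\omega=\nu$. Lemma~\ref{lem:mix} gives $\E m_\omega^2\le\nu^2+o(1)\nu$.

Call $\omega$ \emph{bad} if $\phi_\omega$ has density at least $\alpha$ in a zoom $(0,W)$ with $\codim W\le r$. By Proposition~\ref{prop:inner}, the other towers contribute at most $3\eta\nu$. It remains to show that $\E[m_\omega1_{\rm bad}]\le\eta\nu$. A bad tower has $m_\omega\ge\tau_0$. If $\nu\le\eta\tau_0/2$, it follows that
\[\E[m_\omega1_{\rm bad}]\le\E m_\omega^2/\tau_0\le\eta\nu.\]
If $\nu>\eta\tau_0/2$, it suffices to show that $\Pr[{\rm bad}]=o(1)$. Up to $o(1)$, the density of $\phi_\omega$ in $(0,W)$ is the sum of $\hat F_\omega(Y)$ over the at most $2^{rv}$ maps $Y$ that vanish on $W$. By Proposition~\ref{prop:decode}, whp this is at most $2\sigma+2^{rv}\tau_0+o(1)<\alpha$ for all $W$.
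\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:bip} with a small $\eta\le\epsilon/6$ such that $1/\eta$ is an integer. Let $B=3\cdot2^v\Delta/\eta^3$. Create $B\Pr[L]$ copies of each $L$ and $2B\Pr[M]$ copies of each $M$. Spread weight $2B\Pr[L,M]$ evenly over the pairs formed by a copy of $L$ and a copy of $M$. Each pair receives at most $\Delta/B$.

Next, raise the weight of every pair of vertices, including pairs of weight $0$, to the next strictly larger multiple of $\eta/B$. This adds at most $3\eta$ to each degree. Multiplying all weights by $b=B/\eta$ gives the multigraph $G$. We argue with the weights before this multiplication. Put $k=1+\frac52\sigma B$.

If the formula is satisfiable, the members of $\mathcal L_0\cup\mathcal M_0$ have at least $k-1$ copies. Splitting off $k-1$ of them as singletons costs at most
\[2B(1+2\eta)\sigma+3\eta(k-1)\le(4/5+5\eta)(k-1).\]

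Suppose that the formula is unsatisfiable. Let $A$ be a set of fewer than $k$ vertices. Let $F_0(M)$ and $F_1(L)$ be the fractions of the copies of $M$ and of $L$ that lie in $A$. Then $|A|=2B\,\E F_0+B\,\E F_1$, so $\E F_0\le2\sigma$. The edges touching $A$ have weight at least
\begin{equation}\label{eq:touch}
2B\,\E\big[F_0+F_1(1-F_0)\big]=|A|-2B\,\E\big[F_1(F_0-\tfrac12)\big]\ge|A|-8B\eta\,\E F_0\ge(1-4\eta)|A|.
\end{equation}

Consider a $k'$-cut of weight $c$, where $k'\le k$, and set aside its largest part. As in~\cite{Man}, we treat the small and large parts separately. Call one of the remaining parts \emph{small} if it has at most $\eta B/(2\Delta)$ vertices, and \emph{large} otherwise.

Each pair has weight at most $2\Delta/B$, so a vertex of a small part sends weight at most $\eta$ into its own part. Apply~\eqref{eq:touch} to a set with one vertex from each small part. It shows that there are at most $c/(1-5\eta)$ small parts.

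A large part misses at least $3B/2$ vertices, so its boundary has weight at least $\frac{\eta B}{2\Delta}\cdot\frac{3B}2\cdot\frac\eta B\ge2/\eta$. Hence there are at most $\eta c$ large parts. Together these bounds give $c\ge(1-6\eta)(k'-1)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:kernel}]
We use the following result of Dell and van Melkebeek~\cite{DvM}. Let $t$ be a polynomial. Suppose that a polynomial time player can decide the OR of $t(p)$ instances of length at most $p$ of a language by sending $O(t(p)\log t(p))$ bits to an unbounded oracle. Then the language is in coNP/poly.

Fix $\delta$, and fix $\epsilon$ with $\alpha(4/5+\epsilon)<1-\epsilon$. Consider SAT with formulas of length $n$ padded to length $p=2^{\lceil n^\delta\rceil}+n$. Given $t$ instances, bring the formulas to a common length and apply Theorem~\ref{thm:main} to each. Identify one vertex from each of the resulting graphs.

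If some formula is satisfiable, the combined graph has a $k$-cut of weight at most $(4/5+\epsilon)b(k-1)$. Any $k$-cut induces $k_i$-cuts of the individual graphs, with $k_i\le k$ and $\sum_i(k_i-1)\ge k-1$. So if no formula is satisfiable, every $k$-cut has weight at least $(1-\epsilon)b(k-1)$.

Both $k$ and the budget $b(k-1)$ are polynomial in $p$, independently of $t$. The player sends an $\alpha$-approximate kernel to the oracle, receives an optimal solution of it, and lifts this solution to decide the OR. For a large enough polynomial $t$, this places padded SAT in coNP/poly. Removing the padding gives the stated circuits.
\end{proof}

\section{Conclusion}\label{sec:concl}

We showed that, unless NP has subexponential algorithms, no polynomial time algorithm approximates \mkk{} within a constant below $5/4$. So the superpolynomial dependence on $k$ in the scheme of~\cite{LSS} is needed already for every fixed $\epsilon<1/4$.

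Two questions remain. The first is whether the same bound holds under P${}\neq{}$NP. Our towers have constant height, and a polynomial size substitute seems to need a different construction. The second is the range between $5/4$ and $2$, both for algorithms and for lossy kernels. Our graphs cannot give more than $5/4$, since scattered right vertices always provide a $k$-cut of weight about $b(k-1)$.

\end{document}
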